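\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\BSO}{B\mathrm{SO}}
\DeclareMathOperator{\ke}{k}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\ch}{ch}

\begin{document}
\title{The K--area inequality on non-spin manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

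\begin{abstract}
We show that Gromov's K--area inequality is false without a spin hypothesis in every dimension $n\geq 4$. If a closed connected oriented manifold of dimension $n\geq 5$ admits positive scalar curvature, then its metrics with $\scal \geq 1$ have bounded K--area if and only if the universal covering is spin. On simply connected manifolds we determine the individual bundles which obey such an inequality, and we show that the stable $2$--systole is unbounded if there is no spin$^c$ structure.
\end{abstract}
\keywords{K--area, K--cowaist, scalar curvature, totally non-spin manifolds, toric orbifolds, stable systole}
\subjclass[2020]{53C21 (53C23, 53C27, 57R65)}
\maketitle

\section{Introduction}

The K--area $\ke (M_g)$ of a closed oriented Riemannian manifold measures how small the curvature of a vector bundle with a nonzero Chern number can be. Gromov defined it in \cite{Gr96} and proved the K--area inequality
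\begin{equation}\label{ineq}
\min \scal _g\cdot \ke (M_g)\leq C_n
\end{equation}
for spin manifolds $M^n$ of positive scalar curvature. Listing built his K--area homology \cite{Li} on this invariant, and he obtained estimates for certain non-spin manifolds under an additional curvature assumption on an auxiliary bundle. Since neither side of (\ref{ineq}) refers to a spin structure, the basic question is whether one is needed. The evidence from neighboring problems suggests that it is not. Gromov expects that the spin condition can be removed from the area extremality theorems \cite[Section 4]{Gr17}. Wang, Wang, Xie and Zhu \cite{WWXZ} removed it from Llarull's theorem for distance nonincreasing maps. Moreover, manifolds of infinite K--area are rationally essential by a theorem of Hanke \cite{Ha}, and the recent preprint \cite{OAI} excludes positive scalar curvature on all rationally essential manifolds. Accordingly, the left hand side of (\ref{ineq}) is finite for each single metric of positive scalar curvature.

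We prove that (\ref{ineq}) is nevertheless false for non-spin manifolds in every dimension $n\geq 4$, whatever the constant. Oriented manifolds of smaller dimension are spin. For each $\epsilon >0$ there is a connected sum of copies of $\CP ^2$ and $\overline{\CP }{}^2$ which carries a metric with $\scal >1$ and a line bundle with $c_1^2=1$ and curvature less than $\epsilon $ (theorem \ref{thmfour}). In higher dimensions the manifold can be kept fixed, and we obtain a complete answer. If $M^n$ is connected, admits positive scalar curvature and $n\geq 5$, then the left hand side of (\ref{ineq}) is bounded on the metrics of positive scalar curvature if and only if the universal covering of $M$ is spin. If it is not spin, \emph{every} Hermitian bundle on $M$ with $c_1=0$ has connections of arbitrarily small curvature with respect to suitable metrics with $\scal >1$ (theorem \ref{thmmain}). For simply connected $M$ we decide the question bundle by bundle. A bundle $\cE $ with a nonzero Chern number satisfies an inequality $\min \scal _g\leq C\| R^\cE \| _g$ for all metrics and connections if and only if $w_2(M)$ vanishes on the kernel of $c_1(\cE ):H_2(M;\Z )\to \Z $ (theorem \ref{thmbundle}). This is exactly the case in which a spin or spin$^c$ Dirac operator proves such an inequality. As an application, the spin$^c$ hypothesis in the recent bounds for the stable $2$--systole (cf.~\cite{St,CHZ,Ts}) cannot be dropped, not even for manifolds with the rational cohomology of $\CP ^3$.

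The reason for the failure is elementary. A flat line bundle on the $2$--torus has almost trivial holonomy along some simple closed geodesic, but in general not along one which bounds for a given spin structure. We use this to cut the moment triangle of $\CP ^2$ into thin triangles. Each of them defines a toric orbifold with $\scal \geq 2$ and an almost flat line bundle. The singular points of these orbifolds cancel in pairs, and their fractional Chern numbers add up to one. The higher dimensional results follow by surgery and bordism. Two questions are not decided here. Our $4$--manifold depends on $\epsilon $, and we do not know whether it can be fixed. Furthermore, we construct connections and not area contracting maps, so that Gromov's expectation on area extremality is not refuted.

Note that the tools which enter the construction have a history of their own. The passage from rational polygons to orbifolds is standard in toric geometry (cf.~\cite{LT}). Equivariant surgery for positive scalar curvature goes back to B\'erard-Bergery \cite{BB}, and Wiemeler \cite{Wi} obtained positive scalar curvature from circle actions with fixed sets of codimension two. The bordism argument is that of Gromov and Lawson \cite{GL}. Our surgery result is a quantitative relative of Fukumoto's theorem on finiteness of the K--area \cite{Fu} and of the spin$^c$ surgery theorem of Botvinnik and Rosenberg \cite{BR}.

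\section{The K--area inequality}

Unless stated otherwise, manifolds are smooth, closed and oriented, but not necessarily connected. For a Hermitian bundle $\cE $ with Hermitian connection on $M_g=(M,g)$ we write $\| R^\cE \| _g$ for the maximum of the operator norms $|R^\cE (v,w)|_{op}$ over all orthonormal pairs $v,w$. The same notation is used for the comass of a $2$--form. In even dimensions the \emph{K--area} is
\[
\ke (M_g):=\Bigl( \inf _{\cE }\| R^\cE \| _g\Bigr) ^{-1},
\]
where $\cE $ runs over all bundles with connection which have a nonzero Chern number. In odd dimensions $\ke (M_g)$ is the supremum of the K--areas of the Riemannian products $M_g\times S^1$ over all lengths of the circle. These are the conventions of \cite{Li}. The invariant is also known as K--cowaist.

The next proposition collects what the Dirac operator gives. It is known (cf.~\cite{Gr96,Li,BH}), and we recall the argument because it supplies one direction of our main theorems.

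\begin{prop}\label{dirac}
Let $M$ be connected of dimension $n=2m$, and let $\cE $ be a bundle of rank $r$ with a nonzero Chern number.
\begin{enumerate}
\item If the universal covering of $M$ is spin, then
\[
\min \scal _g\leq 2n(n-1)\, m^2\, \| R^\cE \| _g.
\]
\item If $c_1(\cE )=dx$, where $d\geq 1$ and $x\in H^2(M;\Z )$ reduces to $w_2(M)$, then
\[
\min \scal _g\leq 2n(n-1)\, (m^2+r/2)\, \| R^\cE \| _g.
\]
\end{enumerate}
\end{prop}

\begin{proof}
Put $u=\widehat{A}(M)$ in the first case and $u=e^{x/2}\widehat{A}(M)$ in the second. The Adams operations satisfy $\ch (\psi _k\cE )=\sum _ik^i\ch _i(\cE )$. Therefore
\[
\int _Mu\cdot \ch (\psi _{k_1}\cE )\cdots \ch (\psi _{k_m}\cE )
\]
is a polynomial of degree at most $m$ in $k_1,\ldots ,k_m$. Its coefficients in degree $m$ are the numbers $\int \ch _{i_1}(\cE )\cdots \ch _{i_m}(\cE )$, which do not all vanish. So it is nonzero at some point of $\{ 0,\ldots ,m\} ^m$. Now $\psi _k\cE $ is an integral combination of tensor products of exterior powers of $\cE $ of total degree $k$. We obtain a bundle $\cF $ with $\int u\cdot \ch (\cF )\neq 0$ and $\| R^\cF \| _g\leq m^2\| R^\cE \| _g$.

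In the second case this integral is the index of the spin$^c$ Dirac operator twisted with $\cF $. We give the line bundle $\cL $ with $c_1(\cL )=x$ the connection induced by $\cL ^d\cong \det \cE $, so that $\| R^\cL \| _g\leq r\| R^\cE \| _g$. In the first case the integral is the $L^2$--index of the twisted Dirac operator on the universal covering. This is Atiyah's theorem \cite{At} in the version where a central $\Z _2$--extension of the deck group acts on the spinors, and here we put $R^\cL =0$. In both cases the operator is not invertible, and the Lichnerowicz formula gives
\[
\tfrac14\min \scal _g\leq \tbinom n2\bigl( \| R^\cF \| _g+\tfrac12\| R^\cL \| _g\bigr) .\qedhere
\]
\end{proof}

Applied to $M$ or to $M\times S^1$, the first part proves (\ref{ineq}) with $C_n=n(n+1)^3/2$ whenever the universal covering is spin.

\section{K--area and surgery}

Let $G$ be a closed connected subgroup of a unitary group. The curvature of a $G$--connection is again measured with the operator norm. In order to treat odd dimensions we allow a parameter space $S$, which is a point or a circle. It is a point unless we say otherwise, and if it is a circle we assume $G=\SU (r)$. A \emph{pair} $(M,P)$ consists of a manifold $M$ and a principal $G$--bundle $P\to M\times S$. Such bundles are classified by maps from $M$ to $\cB :=\mathrm{Map}(S,BG)$. Since $B\SU (r)$ is $3$--connected, $\cB $ is simply connected and $\pi _2(\cB )=\pi _1(G)$ in both cases.

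\begin{defn}
A pair $(M,P)$ is \emph{$\epsilon $--small} if there are a metric $g$ on $M$ with $\scal _g>1$ and a connection on $P$ whose restriction to each slice $M\times \{ s\} $ satisfies $\| R\| _g<\epsilon $. The bundle $P$ is \emph{negligible} if $(M,P)$ is $\epsilon $--small for every $\epsilon >0$. A class in $H_n(\cB ;\Z )$, or in an oriented bordism group $\Omega _n(B\pi \times \cB )$ with $\pi $ a discrete group, is \emph{negligible} if it is represented by an $\epsilon $--small pair for every $\epsilon >0$.
\end{defn}

We use the same words for Hermitian vector bundles. Negligible classes form subgroups. They are preserved by homomorphisms $G\to G'$, because these increase the norm of the curvature at most by a constant factor.

\begin{rem}\label{fibration}
Let $Q\to B$ be a fiber bundle whose structure group acts isometrically on the fiber $(X,g)$, where $\scal _g>1$. Suppose that $P\to Q$ has a connection with $\| R\| _g<\epsilon $ on each fiber. Then $(Q,P)$ is $\epsilon $--small. Indeed, consider a connection metric $g+\ell ^2g_B$ and let $\ell \to \infty $. Its scalar curvature converges to $\scal _g$, and the components of $R$ with a horizontal argument converge to zero.
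\end{rem}

We need two facts from the surgery construction of Gromov and Lawson \cite{GL}. Complete proofs, including the lower bounds, are in \cite[Sections 2 and 3]{EF}.
\begin{enumerate}
\item[(i)] Suppose that $\scal _g>1$ and that $N\subset M$ is a closed submanifold of codimension $q\geq 3$ with trivial normal bundle. Let $N_\delta $ be the boundary of its $\delta $--neighborhood. For arbitrarily small $\delta $ there is a hypersurface in $M\times \R $ with $\scal >1$ which agrees with $M\times \{ 0\} $ outside a prescribed neighborhood of $N$ and ends in a cylinder $N_\delta \times [t_0,\infty )$. It is defined by a plane curve in the coordinates $(\mathrm{dist}(\cdot ,N),t)$. In particular, it is invariant under the isometries which preserve $N$.
\item[(ii)] If a smooth path $g_t$ of metrics with $\scal >1$ on a closed manifold is traversed slowly enough, then $g_t+\dd t^2$ has $\scal >1$.
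\end{enumerate}
An orthonormal framing and the exponential map identify $N_\delta $ with $N\times S^{q-1}$. In Fermi coordinates $g=g_N+\dd y^2+O(|y|)$. After rescaling by $\delta ^{-2}$, the induced metric of $N_\delta $ therefore differs from the product $N\times S^{q-1}(\delta )$ by $O(\delta )$ in the $C^2$--norm. For small $\delta $ the linear path between these two metrics has $\scal >1$. So by (ii) we may continue the cylinder in (i) until its cross section is the Riemannian product $N\times S^{q-1}(\delta )$.

\begin{prop}\label{surgery}
Let $W$ be the trace of a surgery of codimension $q\geq 3$ leading from $M$ to $M'$, and let $P$ be a $G$--bundle on $W\times S$. If $(M,P)$ is $\epsilon $--small, then so is $(M',P)$.
\end{prop}

\begin{proof}
Fix a metric $g$ and a connection as in the definition. Write $W$ as $M\times [0,1]$ with a handle attached, and extend the core of the handle to a disk $D\subset W$ whose boundary is the surgery sphere $N\subset M=M\times \{ 0\} $. Extend the connection to $W\times S$ in such a way that it is a pull back over $M\times [0,\frac12]$. Choose a metric on $W$ which equals $g+\dd t^2$ on this collar. Multiply it by a function $\geq 1$ which is one near $M$ and very large outside the collar. The resulting metric $\bar g$ satisfies $\| R\| _{\bar g}<\epsilon $ on all slices $W\times \{ s\} $. We give $D$ the induced metric, which is a product near $N$.

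Now choose $\delta $ so small that the product $D\times S^{q-1}(\delta )$ has $\scal >1$. We obtain a metric $g'$ on $M'$ with $\scal >1$ from three pieces: the hypersurface in (i), the long cylinder constructed above, and $D\times S^{q-1}(\delta )$. Define $f:M'\to W$ as the projection to $M$ on the first piece and as the projection to $D$ on the third. On the cylinder put
\[
f(x,v,t)=\exp _x(\delta \, a(t)\, v),\qquad x\in N,\ v\in S^{q-1},
\]
where $a$ decreases from $1$ to $0$, is constant near both ends and satisfies $|a'|\leq 1$. Near the junction of the last two pieces $f$ has the form $(x,v,t)\mapsto (x,\max \{ t,0\} )$, and we replace $\max \{ t,0\} $ near $t=0$ by a smooth $1$--Lipschitz function.

The map $f:(M',g')\to (W,\bar g)$ has Lipschitz constant at most $1+O(\delta )$. Up to homotopy it is the restriction of the deformation retraction $W\to M\cup D$, so it is homotopic to the inclusion of $M'$. Hence the pull back by $f\times \mathrm{id}_S$ is a connection on $P_{|M'\times S}$. For small $\delta $ its curvature on the slices is still less than $\epsilon $.
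\end{proof}

\begin{cor}\label{bordism}
Let $M^n$ be connected, $n\geq 5$ and $\pi =\pi _1(M)$. Suppose that $w_2(M)$ and $P$ define a surjection $\pi _2(M)\to \Z _2\oplus \pi _1(G)$. If the class of $(M,P)$ in $\Omega _n(B\pi \times \cB )$ is negligible, then $P$ is negligible.
\end{cor}

\begin{proof}
We use the handle theorem behind the bordism principle for positive scalar curvature (cf.~\cite{GL} and the proof of the cobordism theorem in \cite{EF}). If $B\to \BSO $ is a fibration, $M_0$ and $M$ are $B$--bordant of dimension $n\geq 5$, and $M\to B$ is $2$--connected, then some $B$--bordism from $M_0$ to $M$ is built from $M_0$ with handles of index at most $n-2$. Our assumption says that $M\to \BSO \times B\pi \times \cB $ is $2$--connected. Take an $\epsilon $--small representative as $M_0$. A handle of index zero adds a sphere with a trivial bundle, and proposition \ref{surgery} applies to all the other handles.
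\end{proof}

\section{Thin triangles}

A line in $\R ^2$ is called \emph{admissible} if it is the zero set of a function
\[
\lambda (y)=\langle \xi ,y\rangle +m,\qquad \xi \in \Z ^2\text{ primitive},\quad m\in \Z .
\]
The line determines $\lambda $ up to sign. We fix one sign for each line and use the same letter for the line and the function. The \emph{denominator} of a point of $\Q ^2$ is its order in $\Q ^2/\Z ^2$. The line through two points $x,x'$ with coprime denominators is admissible: if $\xi $ is a primitive normal vector, the denominator of $\langle \xi ,x\rangle =\langle \xi ,x'\rangle $ divides both of them.

A \emph{triangle} is an ordered triple $\tau =(\lambda _0,\lambda _1,\lambda _2)$ of pairwise nonparallel admissible lines. Its vertex $v_j$ is the intersection of the two lines different from $\lambda _j$, and its \emph{heights} are the numbers $h_j=\lambda _j(v_j)$. These are not Euclidean heights, since the normal vectors may be long. We allow the three lines to pass through one point, in which case all heights vanish. Fix $0<\epsilon <1$. A triangle is \emph{$\epsilon $--thin} if $|h_j|<\epsilon $ for at least two indices $j$.

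Consider the abelian group generated by symbols $[\lambda ,\lambda ']$ for nonparallel admissible lines, subject only to $[\lambda ,\lambda ']=-[\lambda ',\lambda ]$. We put $[\lambda ,\lambda ]:=0$ and
\[
\partial \tau :=[\lambda _0,\lambda _1]+[\lambda _1,\lambda _2]+[\lambda _2,\lambda _0].
\]
The sign $\equiv $ means equality modulo the subgroup generated by all $\partial \tau $ with $\tau $ $\epsilon $--thin. For admissible lines through a common point we have
\begin{equation}\label{telescope}
[\zeta ,\zeta ']+[\zeta ',\zeta '']\equiv [\zeta ,\zeta ''].
\end{equation}
The \emph{standard triangle} is $\tau _0=(y_1,\, y_2,\, 1-y_1-y_2)$. Its lines are listed counterclockwise, and we write $\Delta $ for the region which they enclose.

\begin{prop}\label{thin}
There are $\epsilon $--thin triangles $\tau _1,\ldots ,\tau _N$ with
\[
\partial \tau _0=\partial \tau _1+\cdots +\partial \tau _N.
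\]
\end{prop}

\begin{proof}
Interchanging two lines changes the sign of $\partial \tau $, so it suffices to show $\partial \tau _0\equiv 0$.

\emph{Claim 1: For each $x\in \R ^2$ there are infinitely many pairwise nonparallel admissible lines with $|\lambda (x)|<\epsilon $.} The statement is invariant under $\mathrm{GL}_2(\Z )$. If $x$ is rational, we may assume $x=(a/w,0)$ with integers $a,w$, and we take $\lambda =jwy_1+y_2-ja$ for $j\in \Z $. Otherwise we may assume that $x_1$ is irrational. Then $jx_1+x_2$ is $\epsilon $--close to an integer for infinitely many $j$, and we take $\lambda =jy_1+y_2+m$ with suitable $m$.

\emph{Claim 2: Let $(\lambda ,\zeta ',\zeta '')$ be a triangle such that the denominator of $x=\zeta '\cap \zeta ''$ is one or a prime. If $|\lambda (x)|<\epsilon $, then $\partial (\lambda ,\zeta ',\zeta '')\equiv 0$.} If $\lambda (x)=0$, the triangle is thin. So assume $0<|\lambda (x)|<\epsilon $. Then $\lambda (x)\notin \Z $, and the denominator $w$ of $x$ is a prime. The lattice
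\[
\Lambda =\{ \xi \in \Z ^2\ |\ \langle \xi ,x\rangle \in \Z \}
\]
has index $w$ in $\Z ^2$. The admissible lines through $x$ are given by $\zeta (y)=\langle \xi ,y-x\rangle $, where $\xi \in \Lambda $ is primitive in $\Z ^2$. The primitive normal vector of $\lambda $ is not in $\Lambda $, so each such $\zeta $ meets $\lambda $ in a single point $y_\zeta $. The points $y_\zeta $ are dense in $\lambda $. Indeed, $\lambda $ contains two integral points, and hence a dense set of points with denominator prime to $w$.

We show that the open intervals $I_\zeta =\{ y\in \lambda \ |\ |\zeta (y)|<\epsilon \} $ cover $\lambda $. Let $y\in \lambda $, and suppose first that $y-x$ has irrational slope. The Euclidean algorithm yields a basis of $\Lambda $ on which $\langle \cdot ,y-x\rangle $ has absolute value less than $\epsilon $. Since $w$ is prime, a basis vector of $\Lambda $ is primitive in $\Z ^2$ or lies in $w\Z ^2$. The latter cannot hold for both vectors, because $w\Z ^2$ has index $w^2$. Thus one of them defines a line $\zeta $ with $y\in I_\zeta $. Suppose next that $y-x=ud$ with $u\in \R $ and $d\in \Z ^2$ primitive. Then $\lambda (x)$ is a nonzero integral multiple of $u$, which gives $|u|<\epsilon $. Choose a basis $e,e'$ of $\Z ^2$ with $\langle e,d\rangle =0$ and $\langle e',d\rangle =1$. If $e\in \Lambda $, take $\xi =e$. Otherwise $e$ generates $\Z ^2/\Lambda $, and we take a vector $\xi =e'+je\in \Lambda $. In either case $\xi $ is primitive and $|\langle \xi ,y-x\rangle |\leq |u|<\epsilon $.

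Now define an equivalence relation on the admissible lines through $x$ by
\[
\zeta _1\sim \zeta _2\quad :\Longleftrightarrow \quad [\lambda ,\zeta _1]+[\zeta _1,\zeta _2]+[\zeta _2,\lambda ]\equiv 0.
\]
It is transitive by (\ref{telescope}). If $y_{\zeta _2}\in I_{\zeta _1}$ and $\zeta _1\neq \zeta _2$, the triangle $(\lambda ,\zeta _1,\zeta _2)$ has the two small heights $\lambda (x)$ and $\zeta _1(y_{\zeta _2})$, and so $\zeta _1\sim \zeta _2$. If two of the intervals overlap, their intersection contains some $y_\zeta $, and the corresponding lines are equivalent. Since $\lambda $ is connected, there is only one equivalence class. This proves claim 2.

\emph{Conclusion:} By claim 1, each point of $\Delta $ has a neighborhood on which four pairwise nonparallel admissible lines satisfy $|\lambda |<\epsilon $. Take a linear triangulation of $\Delta $ which is so fine that each closed cell lies in one of these neighborhoods. Move all vertices except the three corners slightly to points with pairwise different prime denominators, keeping the boundary vertices on $\partial \Delta $. Then every edge lies on an admissible line.

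Let $(\lambda _0,\lambda _1,\lambda _2)$ be the sides of a cell in counterclockwise order. One of the four lines which belong to the cell, say $\lambda $, is parallel to none of the sides. Claim 2 gives
\[
\partial (\lambda _0,\lambda _1,\lambda _2)=\partial (\lambda ,\lambda _0,\lambda _1)+\partial (\lambda ,\lambda _1,\lambda _2)+\partial (\lambda ,\lambda _2,\lambda _0)\equiv 0.
\]
Add the left hand sides over all cells, and apply (\ref{telescope}) to the terms at each vertex. At an interior vertex the edges close up to a cycle. At a boundary vertex which is not a corner, the first and the last edge lie on the same line. In both cases the terms cancel. At a corner they add up to the corresponding term of $\partial \tau _0$. Hence $\partial \tau _0\equiv 0$.
\end{proof}

\section{K--area in dimension four}

Put $\T =\R /\Z $. We regard a connection on a principal $\T $--bundle as a real $1$--form $\theta $. The associated line bundle has curvature $2\pi i\, \dd \theta $, and $\dd \theta $ represents its first Chern class up to sign. On $S^5\subset \C ^3$ we write $z_j=\sqrt{\rho _j}\, e^{2\pi i\alpha _j}$ for $j=0,1,2$, so that $\rho =(\rho _0,\rho _1,\rho _2)$ ranges over the standard simplex $\sigma $. Fix once and for all a smooth partition of unity $\chi _0,\chi _1,\chi _2$ on $\sigma $ with $\chi _j=0$ for $\rho _j\leq \frac1{10}$.

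Let $\tau $ be a triangle with lines $\lambda _j=\langle \xi _j,\cdot \rangle +m_j$, vertices $v_j$ and heights $h_j$. The torus $\T ^3$ acts on $S^5\times \T ^2\times \T $ by
\[
t\cdot (z,u,s)=\Bigl( (e^{2\pi it_j}z_j)_j,\ u-\sum t_j\xi _j,\ s-\sum t_jm_j\Bigr) .
\]
We denote the quotient by $P_\tau $. The group $\T ^2\times \T $ acts on it by translations in $(u,s)$, and
\[
X_\tau :=P_\tau /\T =S^5/K,\qquad K=\Bigl\{ t\in \T ^3\ \Big|\ \sum t_j\xi _j=0\in \T ^2\Bigr\} .
\]
The group $K$ is one dimensional. Since the $\xi _j$ are primitive, it acts freely at all points where at most one coordinate $z_j$ vanishes. Thus $X_\tau $ is a $4$--manifold and $P_\tau \to X_\tau $ is a principal $\T $--bundle away from the three points $\rho _j=1$, which we call \emph{corners}.

The functions $\phi =u+\sum \alpha _j\xi _j$ and $\psi =s+\sum \alpha _jm_j$ are $\T ^3$--invariant, and $(\rho ,\phi )$ identifies the open dense subset $\{ z_0z_1z_2\neq 0\} $ of $X_\tau $ with $\mathrm{int}(\sigma )\times \T ^2$. The complement of the corners is orientable, because $K$ lies in a torus acting on $S^5$. We orient it by
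\begin{equation}\label{orientation}
\dd \rho _1\wedge \dd \phi _1\wedge \dd \rho _2\wedge \dd \phi _2.
\end{equation}
This form does not change if $(\rho _1,\rho _2)$ is replaced by $(\rho _2,\rho _0)$ or by $(\rho _0,\rho _1)$.

Define $\mu :=\sum \chi _jv_j:\sigma \to \R ^2$. Then $\lambda _j(\mu )=h_j\chi _j$, and consequently
\begin{equation}\label{theta}
\theta :=\dd s+\langle \mu ,\dd u\rangle +\sum _jh_j\chi _j\, \dd \alpha _j=\dd \psi +\langle \mu ,\dd \phi \rangle .
\end{equation}
The first expression shows that $\theta $ is smooth on $S^5\times \T ^2\times \T $. The second shows that it descends to a $\T ^2$--invariant connection on $P_\tau $.

\begin{prop}\label{orbifold}
There is a universal constant $C$ with the following property. If $\tau $ is $\epsilon $--thin, then $S^5$ has a $\T ^3$--invariant metric whose quotient metric $g$ on $X_\tau $ satisfies
\[
\scal _g\geq 2\qquad \text{and}\qquad \| \dd \theta \| _g\leq C\epsilon
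\]
away from the corners.
\end{prop}

\begin{proof}
By symmetry we may assume $|h_1|,|h_2|<\epsilon $. For $\ell \geq 1$ consider the metric $g_\ell =\ell ^2|\dd z_0|^2+|\dd z_1|^2+|\dd z_2|^2$ on $S^5$. It is isometric to the ellipsoid $|z_0|^2/\ell ^2+|z_1|^2+|z_2|^2=1$ in Euclidean $\C ^3$, which has the second fundamental form
\[
\mathrm{II}=\nu ^{-1}\bigl( \ell ^{-2}|\dd z_0|^2+|\dd z_1|^2+|\dd z_2|^2\bigr) ,\qquad \nu ^2=\ell ^{-4}|z_0|^2+|z_1|^2+|z_2|^2\leq 1.
\]
By the Gauss equation all sectional curvatures are positive, and they are at least one on tangent planes contained in $\{ 0\} \times \C ^2$. A horizontal space of $S^5\to X_\tau $ is a real $4$--dimensional subspace of $\C ^3$, so it contains such a plane. O'Neill's formula yields $\scal _g\geq 2$ for every $\ell $.

By (\ref{theta}), the pull back of $\dd \theta $ to $S^5$ is $\sum h_j\, \dd \chi _j\wedge \dd \alpha _j$. The forms $\dd \chi _j\wedge \dd \alpha _j$ do not depend on $\tau $, and $g_\ell \geq g_1$. Moreover, $|\dd \alpha _0|_{g_\ell }\leq (2\pi \ell \sqrt{\rho _0})^{-1}$, and $\rho _0\geq \frac1{10}$ on the support of $\chi _0$. Hence there is a universal constant $C'$ with
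\[
\| \dd \theta \| _g\leq C'\bigl( |h_0|/\ell +|h_1|+|h_2|\bigr) .
\]
It remains to choose $\ell \geq |h_0|/\epsilon $.
\end{proof}

\begin{prop}\label{four}
For each $\epsilon >0$ there are a closed oriented $4$--manifold $(X,g)$ with $\scal _g>1$ and a principal $\T $--bundle $P\to X$ with a connection $\theta $ such that $\| \dd \theta \| _g<\epsilon $. The torus $\T ^2$ acts isometrically on $X$, and the action lifts to $P$ preserving $\theta $. If $\mu =(\mu _1,\mu _2):X\to \R ^2$ is obtained by evaluating $\theta $ on the two generators of this action, then
\begin{equation}\label{DH}
\int _Xf(\mu )\, \dd \theta \wedge \dd \theta =2\int _\Delta f(y)\, \dd y_1\dd y_2
\end{equation}
for all smooth $f:\R ^2\to \R $. In particular, $\int _Xc_1(P)^2=1$.
\end{prop}

\begin{proof}
Choose $\epsilon '<\min \{ 1,\epsilon /C\} $, and take $\epsilon '$--thin triangles $\tau _1,\ldots ,\tau _N$ as in proposition \ref{thin}. Give each $X_{\tau _a}$ the metric of proposition \ref{orbifold}. We will join these spaces at their corners.

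\emph{The local model.} We label the corner $\rho _0=1$ of $X_\tau $ by $[\lambda _1,\lambda _2]$, and the other two corners cyclically, so that the labels add up to $\partial \tau $. Embed a small ball $U\subset \C ^2$ around the origin in $S^5$ by $(z_1,z_2)\mapsto (\sqrt{1-\rho _1-\rho _2},z_1,z_2)$. Near the corner we then have
\begin{equation}\label{model}
P_\tau =(U\times \T ^2\times \T )/\{ t_0=0\} ,\qquad \theta =\dd s+\langle v_0,\dd u\rangle ,\qquad X_\tau =U/\Gamma .
\end{equation}
Here $v_0=\lambda _1\cap \lambda _2$, and $\Gamma =\{ (t_1,t_2)\ |\ t_1\xi _1+t_2\xi _2=0\} $ is a finite group of order $|\det (\xi _1,\xi _2)|$ which acts freely on $U\setminus \{ 0\} $. In this region $\dd \theta =0$ and $\mu =v_0$. If the two coordinates of $U$ are indexed by the two lines, the model (\ref{model}) and its action of $\T ^2\times \T $ depend only on the unordered pair $\{ \lambda _1,\lambda _2\} $. By (\ref{orientation}), the labels $[\lambda _1,\lambda _2]$ and $[\lambda _2,\lambda _1]$ induce opposite orientations on it.

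The ball $U$ is transversal to the $K$--orbits, because $\xi _1$ and $\xi _2$ are linearly independent. So the quotient metric lifts to a smooth metric on $U$. This metric is invariant under the rotations of $z_1$ and $z_2$, and it is the Euclidean one at the origin. Its exponential map commutes with the rotations and therefore lifts to an isomorphism of the model. Thus we may assume that $(z_1,z_2)$ are normal coordinates.

\emph{Gluing.} Since $\sum \partial \tau _a=\partial \tau _0$, all but three of the $3N$ corners can be grouped in pairs with opposite labels. The remaining three have the labels of $\tau _0$. For these $\Gamma $ is trivial, so they are smooth points for the space, the metric and the bundle. At each of the other corners we apply (i) to the origin of $U$. Using (ii) we continue the cylinder, first along the linear path to a round metric and then through round metrics, until its cross section is $S^3(\delta )$ with the same small $\delta $ at all corners. All these metrics are invariant under the rotations. They descend to $\T ^2$--invariant metrics with $\scal >1$ which end in cylinders over $S^3(\delta )/\Gamma $. The bundle and the flat connection $\theta $ extend over the cylinders by the formulas (\ref{model}).

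Now glue the two cylinders of each pair by the identity of the cross sections of the model. The labels are opposite, so the orientations match. We obtain $X$, $g$, $P$, $\theta $ and the action of $\T ^2$. The metric has been changed only where $\dd \theta =0$, which gives $\| \dd \theta \| _g\leq C\epsilon '<\epsilon $.

\emph{The integral.} Choose a $1$--form $\gamma $ on $\R ^2$ with $\dd \gamma =f\, \dd y_1\wedge \dd y_2$, and choose a base point on each admissible line. Let $J[\lambda ,\lambda ']$ be the integral of $\gamma $ along the path which runs in $\lambda $ from the base point to $\lambda \cap \lambda '$, and then in $\lambda '$ to the base point. This is antisymmetric, and we extend it additively. For every triangle, $J(\partial \tau )$ is the integral of $\gamma $ over the closed polygon $v_0v_1v_2$. By (\ref{theta}) we have
\[
\dd \theta \wedge \dd \theta =2\, \dd \mu _1\wedge \dd \phi _1\wedge \dd \mu _2\wedge \dd \phi _2.
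\]
The map $\mu $ sends the $j$th vertex of $\sigma $ to $v_j$ and the side $\rho _j=0$ into $\lambda _j$. So Stokes' theorem and (\ref{orientation}) show
\[
\int _{X_\tau }f(\mu )\, \dd \theta \wedge \dd \theta =2\int _\sigma \mu ^*\dd \gamma =2J(\partial \tau ).
\]
The cylinders do not contribute, and the sum over $\tau _1,\ldots ,\tau _N$ is $2J(\partial \tau _0)=2\int _\Delta f$.
\end{proof}

\begin{thm}\label{thmfour}
For each $\epsilon >0$ there is an integer $k$ such that the connected sum of $k$ copies of $\CP ^2\# \overline{\CP }{}^2$ carries a metric $g$ with $\scal _g>1$ and a Hermitian line bundle $\cL $ with $\int c_1(\cL )^2=1$ and $\| R^\cL \| _g<\epsilon $. In particular, (\ref{ineq}) fails in dimension four for every constant.
\end{thm}

\begin{proof}
Proposition \ref{four} gives an $\epsilon $--small pair with $c_1^2=1$. Make it connected and simply connected by surgeries on $0$--spheres and circles. These have codimension at least three, and the line bundle extends over the traces. Then take connected sums with copies of $\CP ^2$ and $\overline{\CP }{}^2$, carrying the trivial bundle, until the intersection form is odd and has signature zero. By Wall's theorem \cite{Wa}, simply connected $4$--manifolds with isomorphic intersection forms become diffeomorphic after adding copies of $S^2\times S^2$. Because $(S^2\times S^2)\# \CP ^2\cong \CP ^2\# \CP ^2\# \overline{\CP }{}^2$, we arrive at a manifold of the stated form. Each step preserves $c_1^2$, and the pair remains $\epsilon $--small by proposition \ref{surgery}.
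\end{proof}

\begin{rem}
The construction collapses the circle with direction $\xi _j$ in the torus $\T ^2$ over the side $\rho _j=0$. A spin structure on $\T ^2$ is compatible with this only if it bounds on that circle. If it bounds on the circles $(1,0)$ and $(0,1)$, the compatible directions are those with odd coordinate sum. The corresponding lines satisfy $|\lambda (\frac12,\frac12)|\geq \frac12$. So claim 1 in the proof of proposition \ref{thin} is the step which has no spin analog.
\end{rem}

\section{Products and bordism}

The torus action in proposition \ref{four} allows us to pass to higher dimensions without multiplying the Chern numbers by large integers. This is what makes it possible to prescribe the bundle.

\begin{prop}\label{torus}
If $T$ is a torus and $k\geq 2$, every class in $H_{2k}(BT;\Z )$ is negligible.
\end{prop}

\begin{proof}
Let $\beta _k\in H_{2k}(B\T ;\Z )$ be dual to $c_1^k$, and write $k=j+2$. Take $X$, $P$ and $\theta $ from proposition \ref{four}. Let $\T $ act on $S^{2j+1}$ by the Hopf action, with connection form $\eta $, and on $P$ and $X$ as the first factor of $\T ^2$. The form $\hat \theta =\theta -\mu _1\eta $ descends to a connection on the principal $\T $--bundle
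\[
(S^{2j+1}\times P)/\T \longrightarrow Q:=(S^{2j+1}\times X)/\T .
\]
It restricts to $\theta $ on the fibers of $Q\to \CP ^j$, so this pair is $2\pi \epsilon $--small by remark \ref{fibration}. Using (\ref{DH}) we compute
\[
\begin{split}
\int _Q(\dd \hat \theta )^{j+2}&=\pm \int _{S^{2j+1}\times X}\eta \wedge (\dd \theta -\mu _1\dd \eta )^{j+2}=\pm \binom{j+2}{2}\int _X\mu _1^j\, \dd \theta \wedge \dd \theta \\
&=\pm (j+2)(j+1)\int _\Delta y_1^j\, \dd y_1\dd y_2=\pm 1.
\end{split}
\]
Hence $\beta _k$ is negligible for all $k\geq 2$. The diagonal $\T \to \T ^2$ maps $\beta _2$ to $\beta _2\times \beta _0+\beta _1\times \beta _1+\beta _0\times \beta _2$, which shows that $\beta _1\times \beta _1$ is negligible as well.

The homology of $BT$ has a basis of cross products $\beta _{k_1}\times \cdots \times \beta _{k_l}$. Up to the order of the factors, each basis element of degree at least four is the product of one of the classes above with the class of a product of projective spaces. Remark \ref{fibration} completes the proof.
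\end{proof}

We apply this to the groups
\begin{equation}\label{groups}
G=\{ (A,z)\in \mathrm{U}(r)\times \mathrm{U}(1)^b\ |\ \det A=\kappa (z)\} ,
\end{equation}
where $r\geq 1$, $b\geq 0$ and $\kappa $ is a character of $\mathrm{U}(1)^b$. For $b=0$ this is $\SU (r)$, and for $r=1$ it is a torus. In general $G$ is an extension of $\mathrm{U}(1)^b$ by $\SU (r)$, so it is connected and $\pi _1(G)=\Z ^b$. Let $T\subset G$ be the torus on which $A$ is diagonal. Then $BT\to BG$ is the flag bundle of a vector bundle of rank $r$. By the Leray--Hirsch theorem $H^*(BG;\Z )$ is a direct summand of $H^*(BT;\Z )$. It follows that $H_*(BG;\Z )$ is free and concentrated in even degrees, and that $H_*(BT;\Z )\to H_*(BG;\Z )$ is surjective. Thus every class of degree at least four in $H_*(BG;\Z )$ is negligible.

\begin{prop}\label{kernel}
Let $G$ be as in (\ref{groups}), let $\pi $ be a discrete group and $n\geq 3$. If $b=0$ or if $\pi $ is trivial, every class in the kernel of $\Omega _n(B\pi \times BG)\to \Omega _n(B\pi )$ is negligible.
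\end{prop}

\begin{proof}
Fix $\epsilon >0$. Represent a homogeneous basis of the reduced homology of $BG$ by pairs $(Q_i,P_i)$, and choose them $\epsilon $--small whenever $\dim Q_i\geq 4$. Let $q_i\in \Omega _*(BG)$ be the difference of $(Q_i,P_i)$ and of $Q_i$ with the trivial bundle. Since the homology of $BG$ is free and is represented by manifolds, the Atiyah--Hirzebruch spectral sequence collapses. So $\Omega _*(BG)$ is a free $\Omega _*$--module on the point and the $q_i$. Freeness gives the K\"unneth isomorphism
\[
\Omega _*(B\pi )\otimes _{\Omega _*}\Omega _*(BG)\cong \Omega _*(B\pi \times BG).
\]
Hence each class in the kernel is a sum of products $[N_i\to B\pi ]\times q_i$.

If $\dim Q_i\geq 4$, such a product has an $\epsilon $--small representative by remark \ref{fibration}, applied with fiber $Q_i$. The case $\dim Q_i=2$ occurs only if $b>0$, and then $\pi $ is trivial. By \cite{GL}, every class of positive degree in $\Omega _*$ has a representative of positive scalar curvature. So we may assume that $N_i$ has $\scal >1$, and we apply remark \ref{fibration} with fiber $N_i$ and a connection pulled back from $Q_i$.
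\end{proof}

\begin{prop}\label{flexible}
Let $M^n$ be a connected manifold which admits positive scalar curvature, where $n\geq 5$. Let $P\to M$ be a $G$--bundle with $G$ as in (\ref{groups}), and let $x_1,\ldots ,x_b\in H^2(M;\Z )$ be the Chern classes of the line bundles associated to the factors of $\mathrm{U}(1)^b$. Suppose that
\[
(w_2(M),x_1,\ldots ,x_b):\pi _2(M)\to \Z _2\oplus \Z ^b
\]
is surjective, and that $b=0$ or $M$ is simply connected. Then $P$ is negligible.
\end{prop}

\begin{proof}
The trivial bundle on $M$ is negligible. The bordism classes of $P$ and of the trivial bundle differ by an element of the kernel in proposition \ref{kernel}, with $\pi =\pi _1(M)$. Now apply corollary \ref{bordism}.
\end{proof}

\section{K--area on totally non-spin manifolds}

A connected manifold is \emph{totally non-spin} if its universal covering is not spin. Equivalently, $w_2:\pi _2(M)\to \Z _2$ is surjective. The previous results combine as follows.

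\begin{thm}\label{thmmain}
Let $M^n$ be a closed connected oriented manifold which admits positive scalar curvature, where $n\geq 5$. Then
\[
\sup \{ \ke (M_g)\ |\ \scal _g\geq 1\}
\]
is finite if and only if the universal covering of $M$ is spin, and in that case it is at most $n(n+1)^3/2$. If $M$ is totally non-spin, then for every Hermitian bundle $\cE \to M$ with $c_1(\cE )=0\in H^2(M;\Z )$ and every $\epsilon >0$ there are a metric $g$ and a Hermitian connection on $\cE $ with
\[
\scal _g>1\qquad \text{and}\qquad \| R^\cE \| _g<\epsilon .
\]
\end{thm}

\begin{proof}
The bound follows from proposition \ref{dirac}. Let $M$ be totally non-spin. A bundle with $c_1=0$ has structure group $\SU (r)$, so the last statement is the case $b=0$ of proposition \ref{flexible}. It remains to show that the supremum is infinite. Put $k=\lfloor n/2\rfloor \geq 2$. By Bott periodicity there is an $\SU (k)$--bundle $\cE _0\to S^{2k}$ with $\ch _k(\cE _0)\neq 0$. If $n=2k$, we apply the last statement to the pull back of $\cE _0$ by a map $M\to S^{2k}$ of degree one.

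Suppose $n=2k+1$, and let the parameter space $S$ be a circle. Fix a line bundle $\cH \to S^1\times S$ of degree one with a connection. To an $\SU (k)$--bundle $\cE \to Y$ we assign the $\SU (2k)$--bundle
\[
\Phi (\cE )=(\cE \otimes \cH )\oplus (\cH ^*)^{\oplus k}\longrightarrow (Y\times S^1)\times S.
\]
This operation respects bordisms. It also preserves $\epsilon $--small pairs, because $\cH $ is flat on each $S^1\times \{ s\} $. The bordism class of $(S^{2k},\cE _0)$ is negligible by proposition \ref{kernel}. Hence so is the class of $(S^{2k}\times S^1,\Phi (\cE _0))$.

Consider the disjoint union of $M$ and $S^{2k}\times S^1$. The first component carries the trivial bundle and its classifying map to $B\pi $, where $\pi =\pi _1(M)$. The second carries $\Phi (\cE _0)$ and the constant map. This is a negligible class in $\Omega _n(B\pi \times \cB )$. Form the connected sum, and then do surgery on a circle $\{ \ast \} \times S^1$ with the product framing. The result is diffeomorphic to $M$. The map to $B\pi \times \cB $ extends over the trace, since $\cB $ is simply connected and the circle is mapped to a point of $B\pi $. At the other end we obtain the classifying map of $M$ and a bundle $\cF \to M\times S$. By corollary \ref{bordism}, $\cF $ is negligible. Chern numbers are bordism invariants, so
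\[
\int _{M\times S}\ch (\cF )=\pm \int _{S^{2k}}\ch _k(\cE _0)\neq 0.
\]
Choose $g$ with $\scal _g>1$ and a connection on $\cF $ with curvature less than $\epsilon $ on all slices. If $S$ is long enough, the curvature on $M_g\times S$ is less than $\epsilon $ as well. Thus $\ke (M_g)>1/\epsilon $.
\end{proof}

If $c_1(\cE )\neq 0$, a root of the determinant of $\cE $ may define a spin$^c$ structure. On simply connected manifolds this is the only further obstruction.

\begin{thm}\label{thmbundle}
Let $M^n$ be closed and simply connected, where $n\geq 6$ is even, and let $\cE \to M$ be a Hermitian bundle with a nonzero Chern number. The following are equivalent.
\begin{enumerate}
\item There is a constant $C>0$ with $\min \scal _g\leq C\| R^\cE \| _g$ for all metrics $g$ on $M$ and all Hermitian connections on $\cE $.
\item The class $w_2(M)$ vanishes on the kernel of $c_1(\cE ):H_2(M;\Z )\to \Z $.
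\end{enumerate}
\end{thm}

\begin{proof}
Cohomology classes of degree two are the same as homomorphisms on $H_2(M;\Z )=\pi _2(M)$. If $c_1(\cE )\neq 0$, write $c_1(\cE )=dx$ with $d\geq 1$ and $x:H_2(M;\Z )\to \Z $ surjective. If (2) holds, then either $w_2(M)=0$, or $c_1(\cE )\neq 0$ and $w_2(M)$ is the reduction of $x$. So (1) follows from proposition \ref{dirac}.

Suppose that (2) fails. Then $M$ is not spin, and so it admits positive scalar curvature by \cite{GL}. If $c_1(\cE )=0$, theorem \ref{thmmain} shows that (1) fails. Otherwise let $\cL $ be the line bundle with $c_1(\cL )=x$. An isomorphism $\det \cE \cong \cL ^d$ turns $(\cE ,\cL )$ into a $G$--bundle, where $G$ is the group (\ref{groups}) with $b=1$ and $\kappa (z)=z^d$. The image of $(w_2,x)$ contains $(1,0)$ and projects onto $\Z $, so it is all of $\Z _2\oplus \Z $. By proposition \ref{flexible} the bundle is negligible, and (1) fails.
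\end{proof}

The \emph{stable $2$--systole} of a Riemannian manifold is the least stable norm of a class of infinite order in $H_2(M;\Z )$.

\begin{cor}\label{systole}
Let $M^n$ be closed and simply connected with $n\geq 5$ and $b_2(M)>0$. If $M$ has no spin$^c$ structure, then it carries metrics with $\scal >1$ and arbitrarily large stable $2$--systole.
\end{cor}

\begin{proof}
The class $w_2(M)$ is nonzero on the torsion subgroup of $H_2(M;\Z )$, since otherwise it would have an integral lift. Hence $(w_2,x_1,\ldots ,x_b)$ is surjective for a basis $x_1,\ldots ,x_b$ of $H^2(M;\Z )$. Apply proposition \ref{flexible} with $r=1$. For each $\epsilon >0$ we obtain a metric with $\scal >1$ for which every $x_j$ is represented by a closed form of comass less than $\epsilon $. A homology class of infinite order pairs with some $x_j$ to a nonzero integer, so its stable norm is at least $1/\epsilon $.
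\end{proof}

Conversely, suppose that $M$ is spin$^c$ and that its top real cohomology is generated by a product of classes of degree two. Then the stable $2$--systole of metrics with $\scal \geq 1$ is bounded in terms of $n$ and $b_2(M)$ by a theorem of Tsiamis \cite{Ts}, which extends work of Stryker \cite{St} and of Cecchini, Hirsch and Zeidler \cite{CHZ}. So for simply connected manifolds of dimension $n\geq 6$ with this cohomological property, a bound exists exactly in the spin$^c$ case.

\begin{rem}
On noncompact manifolds the K--area is defined with bundles and connections which are trivial outside a compact set. It is finite for complete spin manifolds of uniformly positive scalar curvature (cf.~\cite{Gr96} and \cite[Section 5]{Li}). Without the spin condition even finiteness fails, in every even dimension $n\geq 4$. Take connected $\frac1j$--small pairs $(M_j,\cE _j)$ with nonzero Chern numbers, $j=1,2,\ldots $. Pull each connection back by a $3$--Lipschitz map which is homotopic to the identity and collapses two small balls to their centers. The new connection is trivial on these balls and has curvature less than $9/j$. Use (i) and (ii) inside the balls to join $M_j$ to $M_{j+1}$ by a neck of length at least one. The resulting manifold is complete and has $\scal >1$. Each $\cE _j$ extends trivially to it, so its K--area is infinite.
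\end{rem}

We conclude with two examples in dimension six. First let $M=\CP ^2\times \CP ^1$, with the standard generators $x,y$ of $H^2(M;\Z )$, so that $w_2(M)$ is the reduction of $x$. The line bundle with $c_1=x+2y$ satisfies the inequality of theorem \ref{thmbundle}. The line bundles with $c_1=x+y$ and $c_1=2x+y$ do not, although all three are ample. Thus the K\"ahler class $x+y$ has arbitrarily small comass for suitable metrics with $\scal >1$, whereas the comass of $x+2y$ stays away from zero.

Next let $W_0$ be the complement of an open ball in the Wu manifold $\SU (3)/\mathrm{SO}(3)$, and put $N=\partial (W_0\times D^2)$. Then $N$ is a simply connected rational homology $6$--sphere with $H_2(N;\Z )=\Z _2$ and $w_2(N)\neq 0$. The manifold $\CP ^3\# N$ has the rational cohomology ring of $\CP ^3$. Among metrics with $\scal \geq 1$, the K--area and the stable $2$--systole are bounded on $\CP ^3$. By theorem \ref{thmmain} and corollary \ref{systole}, both are unbounded on $\CP ^3\# N$.

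\end{document}
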